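# Normal numbers with discrepancy below Levin's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $b\ge2$ we construct a real number $x$ such that the first $N$ terms of $(\{b^nx\})$ have discrepancy $O\big(N^{-1}(\log N)^{3/2}(\log\log N)^{5/2}\big)$. The best previous bound was Levin's $O(N^{-1}(\log N)^2)$, from 1999. The construction joins the cycles of a linear shift register with random, periodically varying coefficients. We also show that the minimal normality measure of a binary word of length $N$ has order exactly $\log N$.

## 1. Introduction

For an integer $b\ge2$ and a real number $x$, put
$$\Delta_N(x;b)=\sup_{0\le\alpha<\beta\le1}\Big|\#\{0\le n<N:\alpha\le\{b^nx\}<\beta\}-N(\beta-\alpha)\Big|.$$
This is $N$ times the usual discrepancy, and $x$ is normal to base $b$ if and only if $\Delta_N=o(N)$. Korobov [7] asked how slowly $\Delta_N$ can grow. To our knowledge, the best previous results are the following.

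- For every $x$, one has $\Delta_N\gg\log N$ infinitely often (Schmidt [12]).
- In every base there is an $x$ with $\Delta_N\ll(\log N)^2$ (Levin [9]). Becher and Carton [3] extended this bound to concatenations of nested perfect necklaces, a variant of de Bruijn sequences.
- The order $(\log N)^2$ is exact for Levin's number in every prime base (Hofer and Larcher [5, 6]).

Hofer and Larcher ask whether any number does better than $(\log N)^2$. In [6] they note that their results might support the guess that none does. We show that the exponent $2$ is not optimal.

**Theorem 1.** *For every integer $b\ge2$ there is a computable real number $x$ such that*
$$\Delta_N(x;b)=O_b\big((\log N)^{3/2}(\log\log N)^{5/2}\big)\qquad(N\to\infty).$$

We do not improve Schmidt's lower bound, so the exact order in Korobov's problem remains open.

The deterministic part of the construction also settles the order of magnitude in a related problem. For $W\in\{0,1\}^N$, let $T(W,N',w)$ count the occurrences of a word $w$ that start in the first $N'$ positions of $W$. The *normality measure* of Mauduit and Sárközy [10] is
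$$\mathcal N(W)=\max_{1\le n\le\log_2N}\ \max_{w\in\{0,1\}^n}\ \max_{1\le N'\le N+1-n}\big|T(W,N',w)-N'2^{-n}\big|.$$
Alon, Kohayakawa, Mauduit, Moreira and Rödl [2] proved $\min_W\mathcal N(W)\ge(\frac12+o(1))\log_2N$. Aistleitner [1] proved $\min_W\mathcal N(W)\ll(\log N)^2$.

**Theorem 2.** *For every $N\ge2$ there is an explicit $W\in\{0,1\}^N$ with $\mathcal N(W)<2\log_2N$. Hence $\min_W\mathcal N(W)=\Theta(\log N)$.*

**Method.** Chang, Ezerman, Ling and Wang [4] construct de Bruijn sequences by joining the cycles of a linear feedback shift register. They write states in coordinates adapted to the factors of the register, so that locating a window becomes a problem about the factors. Our construction is loosely similar: we take a cascade of first-order registers, and use the coordinates of a cycle as the digits of the time at which it is visited. Each stage of the cascade is a twisted form of Lempel's homomorphism [8]. The layout in blocks is Levin's.

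With $m\asymp\log N$, the discrepancy becomes a sum of $O(m^2)$ bounded terms, one for each offset in a block and each word length. Bounding them separately gives Levin's estimate. We obtain cancellation from two sources.

1. Random register coefficients make most terms behave like martingale differences.
2. A bias survives where a cycle follows the test word for a long time. We cancel it by adding a suitable rational number.

## 2. Registers and cycle joining

Let $B=q_1\cdots q_\omega$ be the factorization of an integer $B\ge2$ into powers of distinct primes, and let $R=\mathbb F_{q_1}\times\dots\times\mathbb F_{q_\omega}$. Identify the digits $0,\dots,B-1$ with $R$, using the Chinese remainder theorem and fixed bijections $\mathbb Z/q_i\to\mathbb F_{q_i}$ that send $0$ to $0$.

Linear algebra on words is over $R$, and $\oplus,\ominus$ denote the operations of $R$ on single digits. Inequalities between digits refer to their integer values. Let
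$$\Lambda(c,c')=\{i:c\equiv c'\pmod{q_i}\}$$
be the set of components in which the digits $c,c'$ agree.

Fix $1\le m\le M$. An *array* is a family of units $a_{k,n}\in R^\times$, called *multipliers*, where $0\le k<m$ and $n\in\mathbb Z/M$. Write $a_k=(a_{k,n})_n$. Define operators on sequences $(x_n)_{n\ge0}$ by $S_0=\mathrm{id}$ and
$$(S_{k+1}x)_n=\frac{(S_kx)_{n+1}}{a_{k,n+1}}-\frac{(S_kx)_n}{a_{k,n}}.\tag{1}$$
Then $(S_kx)_n$ is a linear form in $x_n,\dots,x_{n+k}$ whose first and last coefficients are units. So $V_k=\{x:S_kx=0\}$ restricts bijectively onto $R^k$ on any $k$ consecutive positions. When all multipliers equal $1$, this is the register with characteristic polynomial $(X-1)^k$.

For $k<m$, let $A_k$ be the unique sequence that vanishes at positions $0,\dots,k-1$ and satisfies $S_kA_k=a_k$. Its entry at position $k$ is a unit, and $S_{k+1}A_k=0$. Hence $A_0,\dots,A_{k-1}$ is a basis of $V_k$.

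Call the array *closed* if, for every $k<m$, the equation $S_kx=a_k$ has an $M$-periodic solution. In that case every $A_k$ is $M$-periodic, by induction: it differs from a periodic solution by an element of $V_k$.

For an integer $t\equiv\sum_{k<m}t_kB^k\pmod{B^m}$ with digits $t_k$, put
$$u(t)=\sum_{k<m}t_kA_k.$$
For $s\le m$, the first $s$ entries of $u(t)$ are a bijective function of $t\bmod B^s$. For any array, closed or not, we can therefore define a map $\psi$ on words of length at most $m$ by
$$\psi\big(\text{first $s$ entries of }u(t+1)\big)=\text{first $s$ entries of }u(t).$$
It has three properties.

- **(ψ1)** It commutes with taking prefixes.
- **(ψ2)** On words of length $s$, it depends only on the $a_{k,n}$ with $0\le k,n<s$.
- **(ψ3)** If $\psi(vc)=\psi(v)\tilde c$ and $\psi(vc')=\psi(v)\tilde c'$ for digits $c,c'$, then $\Lambda(\tilde c,\tilde c')=\Lambda(c,c')$.

The first two are immediate. For the third, fix $v$. The last letter determines the corresponding digit of $t+1$ by an invertible affine map of $R$. Passing to $t$ either keeps that digit or decreases it by $1$ modulo $B$, depending only on $v$. Another invertible affine map then gives $\tilde c$. Each of these steps preserves $\Lambda$.

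Let $w$ be a word of length $n\le m$, and let $r\in[0,M)$ be an *offset*. If $r+n\le M$, put $w^{[r]}=w$. Otherwise write $w=w'w''$ with $|w'|=M-r$, and put $w^{[r]}=w'\psi(w'')$.

For a closed array, let $\mathbf X$ be the infinite word formed by writing one period of each of $u(0),u(1),u(2),\dots$ in turn. Its positions are numbered from $0$, and it has period $MB^m$.

This is a repeated cycle joining. Each aligned run of $B^k$ blocks joins the cycles in one coset of $V_k$. The $B$ runs forming the next larger run start at the states $0^kc$, $c\in R$, which differ in one place only, and they are joined at those states.

**Lemma 3.** *Let the array be closed and let $|w|=n\le m$. Then $w$ occurs in $\mathbf X$ at position $tM+r$ if and only if $u(t)$ equals $w^{[r]}$ on positions $r,\dots,r+n-1$. This happens for exactly one $t$ in each interval $[sB^n,(s+1)B^n)$.*

*Proof.* The first claim follows from the definition of $\psi$ and the periodicity of $u(t)$. As $t$ runs through the interval, $u(t)$ runs through a coset of $V_n$. This coset restricts bijectively onto $R^n$ on the given positions. ∎

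In particular, the quantity
$$Z_r(t,w)=\#\{0\le t'<t: w\text{ occurs in }\mathbf X\text{ at }t'M+r\}-tB^{-|w|}$$
satisfies $|Z_r(t,w)|<1$ for all $t\ge0$ and $|w|\le m$.

**Proof of Theorem 2.** Take $B=2$ and $m=\lfloor\log_2N\rfloor$. Let $M<2m$ be the least power of $2$ with $M\ge m$, and let all multipliers be $1$. Over $\mathbb F_2$ we have $(1+X)^{M-1}=1+X+\dots+X^{M-1}$. So for every $k<M$ the all-ones sequence is the image under $S_k$ of an $M$-periodic sequence, and the array is closed.

Let $W$ consist of the first $N$ letters of $\mathbf X$. Splitting positions by their residue modulo $M$ writes $T(W,N',w)-N'2^{-|w|}$ as a sum of $M$ values $Z_r(\cdot,w)$. Hence $\mathcal N(W)<M<2\log_2N$. The lower bound is that of [2]. ∎

The period of $\mathbf X$ in this proof is one of the affine necklaces of [3]. The gain comes from Lemma 3, which has no error at the junctions between runs.

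**Conventions.** From now on $B=b^{10}$, so every $q_i\ge1024$. The integer $m$ is large, and
$$M=10m,\qquad \ell=\lceil\log_2m\rceil,\qquad L=4\ell.$$
Implied constants may depend on $b$. Under the measure $\mathbb P_0$, all multipliers are independent and uniform in $R^\times$. Their $\omega$ components are then independent too.

## 3. Random triangles

A finite row $\sigma^0=(\sigma^0_0,\sigma^0_1,\dots)$ and a family of multipliers generate a *triangle* by the rule (1):
$$\bar\sigma^k_i=\sigma^k_i/a_{k,i},\qquad \sigma^{k+1}_i=\bar\sigma^k_{i+1}-\bar\sigma^k_i.$$
Each row is one entry shorter than the previous one. We call $\bar\sigma^k$ the *normalized* row, and $\sigma^k_i,\sigma^k_{i+1}$ the *parents* of $\sigma^{k+1}_i$.

We first work over one field $\mathbb F_q$ with $q\ge1024$, with independent uniform multipliers. Put $\varepsilon=1/(q-1)<2^{-9}$.

Given the rows up to $\sigma^k$, the entries of $\bar\sigma^k$ on the support of $\sigma^k$ are independent and uniform in $\mathbb F_q^\times$. So the law of $(\bar\sigma^{k'})_{k'\ge k}$ depends only on the support of $\sigma^k$. We also have the following property.

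> **(P)** An entry is zero if both parents are zero, and nonzero if exactly one parent is zero. Given the previous rows, $z$ consecutive entries whose parents are all nonzero vanish simultaneously with probability $\varepsilon^z$.

By (P), if $d$ is the first index $\ge i$ with $\sigma^0_d\ne0$, then $\sigma^{d-i}_i\neq0$ surely.

**Lemma 4.** *Consider any random sequence of rows satisfying* (P). *Condition on the rows up to $\sigma^k$, and suppose $\sigma^k_i\ne0$. Then the probability that $\sigma^{k+1}_i,\dots,\sigma^{k+n}_i$ has a prescribed zero pattern with $z$ zeros is at most $\varepsilon^z$.*

*Proof.* Suppose the pattern has a nonzero entry in row $k'\ge k$, followed by a maximal run of $z'$ zeros. If an entry and its left parent vanish, then so does its right parent. Hence row $k'+1$ vanishes at $i,\dots,i+z'-1$.

Since $\sigma^{k'}_i\ne0$, this is possible only if row $k'$ is nonzero at all of $i,\dots,i+z'$. It therefore has probability at most $\varepsilon^{z'}$ given the rows up to $k'$. Multiply these bounds over the runs. ∎

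Call $\sigma\in\mathbb F_q^L$ *free* if it has a nonzero entry with index in $[\ell,3\ell)$. If $\sigma$ is not free, let $d(\sigma)$ be the largest index below $\ell$ of a nonzero entry, or $-1$ if there is none. Call two rows in $\mathbb F_q^L$ *similar* in either of these cases:

- both are free;
- both vanish on $[\ell,L-1)$, they have the same value of $d$, and their last entries are both zero or both nonzero.

**Lemma 5.** *For similar starting rows, the laws of $(\bar\sigma^k)_{k\ge3\ell}$ differ by at most $2\ell(2\varepsilon)^\ell\le2\ell m^{-8}$ in total variation.*

*Proof.* We first prove a claim.

*Claim.* Suppose $\sigma^0_d\ne0$, $0\le p\le d$, $T\ge d+\ell$ and $p+T\le L$. Then $(\sigma^T_0,\dots,\sigma^T_{p-1})$ is within $p(2\varepsilon)^\ell$ of uniform.

Fix $i<p$ and condition on all multipliers with second index greater than $i$. This determines all columns to the right of column $i$, and in particular the values $c_k=\bar\sigma^k_{i+1}$. Column $i$ is then the Markov chain
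$$\sigma^{k+1}_i=c_k-\sigma^k_i/a_{k,i}.$$
Let $D_k$ be the conditional probability that $\sigma^k_i=0$, minus $1/q$. The conditional law of $\sigma^{k+1}_i$ is at distance $|D_k|$ from uniform. Moreover $D_{k+1}=D_k$ if $c_k=0$, and $D_{k+1}=-\varepsilon D_k$ if $c_k\ne0$. So $\sigma^T_i$ is conditionally within $\varepsilon^\nu$ of uniform, where
$$\nu=\#\{k\le T-2:c_k\ne0\}.$$

There is a deterministic $k_0\le d-1$ with $c_{k_0}\ne0$, and $k_0+\ell-1\le T-2$. Apply Lemma 4 to the $2^{\ell-1}$ zero patterns of the next $\ell-1$ entries of column $i+1$. A pattern with $z$ zeros contributes at most $\varepsilon^z\varepsilon^{\ell-z}$ to $\mathbb E\varepsilon^\nu$. Thus $\mathbb E\varepsilon^\nu\le(2\varepsilon)^\ell$. Revealing the $p$ entries from right to left and summing these errors proves the claim.

Now suppose $\sigma^0$ is free. Reversing the rows changes the rule only by a sign, so we may assume $\sigma^0_d\ne0$ for some $d\in[\ell,2\ell)$. The claim with $p=\ell$ and $T=3\ell$ shows that the whole row $\sigma^{3\ell}$ is within $\ell(2\varepsilon)^\ell$ of uniform. This settles the first case.

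In the second case put $d=d(\sigma^0)$. By (P), the support of $\sigma^{2\ell}$ outside $[0,d)$ is deterministic. It contains $d$ if $d\ge0$, contains the last index if $\sigma^0_{L-1}\ne0$, and contains nothing else. If $d>0$, the claim with $p=d$ and $T=2\ell$ shows that the entries in $[0,d)$ are within $\ell(2\varepsilon)^\ell$ of uniform. The support of $\sigma^{2\ell}$ determines the law of the later normalized rows, so the lemma follows. ∎

Now consider a triangle over $R$ with nonzero starting row. Let $H$ be the length of its last nonzero row. After normalization that row is constant, and we let $E\in R\setminus\{0\}$ be its value. Thus $(H,E)=(h,e)$ exactly when the normalized row of length $h$ is constantly $e$. If the starting row is zero, none of these events occurs.

Applying (P) in a component where the row of length $h$ is nonzero gives
$$\mathbb P_0(H=h)\le2^{-9(h-1)}.\tag{2}$$

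## 4. Closed arrays

An array drawn from $\mathbb P_0$ is rarely closed. The next lemma lets us use $\mathbb P_0$ anyway. Call an event *local* if it depends only on the $a_{k,n}$ with $n$ in some arc of $5m$ consecutive residues modulo $M$.

**Lemma 6.** *Let $m$ be large. If local events $\mathcal E_1,\mathcal E_2,\dots$ satisfy $3^{\omega m}\sum_s\mathbb P_0(\mathcal E_s)<1/2$, then some closed array lies in none of them.*

*Proof.* First work over one component $\mathbb F_q$, and regard $S_k$ as an operator on $\mathbb F_q^{\mathbb Z/M}$. It is determined by $a_0,\dots,a_{k-1}$. Put $K_k=\ker S_k^{\mathsf T}$. Then $\dim K_k\le k$ and $\operatorname{im}S_k=K_k^\perp$.

Choose $a_0,\dots,a_{m-1}$ in turn, as follows. At step $k$, *stop* if some nonzero $\lambda\in K_k$ has fewer than $2m$ nonzero entries in some arc of length $5m$. Otherwise choose $a_k$ uniformly from $K_k^\perp\cap(\mathbb F_q^\times)^M$. If the process never stops, the resulting array is closed.

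*Comparison with $\mathbb P_0$.* Suppose we have not stopped at step $k$. Let $I$ be an arc of length $5m$, let $\chi$ be a nontrivial additive character of $\mathbb F_q$, and let $a$ be uniform in $(\mathbb F_q^\times)^M$. Then
$$\mathbb P\big(a\in K_k^\perp\,\big|\,a|_I\big)=\frac1{|K_k|}\sum_{\lambda\in K_k}\mathbb E\big[\chi(\lambda\cdot a)\,\big|\,a|_I\big]=\frac{1+\eta}{|K_k|},$$
where $|\eta|\le q^m\varepsilon^{2m}\le\frac12$. Indeed, each nonzero $\lambda$ has at least $2m$ nonzero entries outside $I$, and each of these contributes a factor $-\varepsilon$.

So the choice of $a_k$ is possible. By Bayes' rule, the conditional law of $a_k|_I$ is at most $3$ times the uniform law. Consequently, for any event $\mathcal E$ determined by $a_0|_I,\dots,a_{k-1}|_I$,
$$\mathbb P(a_0,\dots,a_{k-1}\text{ are chosen and }\mathcal E\text{ holds})\le3^k\,\mathbb P_0(\mathcal E).\tag{3}$$

*The probability of stopping.* For $\lambda\in K_k$, put $\lambda^{(k)}=\lambda$ and
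$$\lambda^{(i)}_n=\big(\lambda^{(i+1)}_{n-1}-\lambda^{(i+1)}_n\big)/a_{i,n}\qquad(0\le i<k).$$
Then $\lambda^{(0)}=S_k^{\mathsf T}\lambda=0$. Let $I$ be the arc of length $5m$ ending at $p$, and put
$$\rho^s=(\lambda^{(k)}_{p-s},\dots,\lambda^{(1)}_{p-s},0,0,\dots).$$
These rows satisfy
$$\rho^{s+1}_i=\rho^s_i+a_{k-1-i,\,p-s}\,\rho^s_{i+1}\quad(0\le i<k),\qquad \rho^s_0=\lambda_{p-s}.$$
In particular, $\lambda\ne0$ implies $\rho^0\ne0$.

Fix one of the fewer than $q^m$ nonzero values of $\rho^0$, and generate $\rho^1,\dots,\rho^{5m-1}$ by this recursion. It uses only multipliers in $I$, and under $\mathbb P_0$ it satisfies (P). We have $\rho^{s_0}_0\ne0$ for a deterministic $s_0<m$.

If fewer than $2m$ of the values $\rho^s_0$ are nonzero, then at least $2m$ of the $4m$ values after $s_0$ vanish. By Lemma 4 this has probability at most $2^{4m}\varepsilon^{2m}$. Summing over $k$, $I$ and $\rho^0$, and using (3), we find that the process stops with probability at most
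$$10m^2(48q\varepsilon^2)^m\le10m^2\,20^{-m}.$$

Run the process independently in the $\omega$ components. With probability at least $1/2$ none of them stops. By (3), the probability that none stops and $\mathcal E_s$ holds is at most $3^{\omega m}\mathbb P_0(\mathcal E_s)$. The lemma follows. ∎

## 5. The translation

For a real number $\theta$, write $\theta_n=\{B^n\theta\}$. Call $\varphi:\mathbb R/\mathbb Z\to[-1,1]$ *admissible* if $\int\varphi=0$ and $\varphi$ is constant on each part of some partition of the circle into $B$ arcs.

**Lemma 7.** *For large $m$ there is $\theta\in[0,1)$, with $M$-periodic base-$B$ expansion, that has the following property. Let $\varphi_0,\dots,\varphi_{m-1}$ be any admissible functions. Let $\mathcal I$ be any family of pairs $(r,J)$, where $r\in[0,M)$ and $J\subseteq[0,m)$ is an interval of integers, such that intervals with the same $r$ are disjoint. Then*
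$$\sum_{(r,J)\in\mathcal I}\Big|\sum_{j\in J}\varphi_j(\theta_{r+j})\Big|\ll(|\mathcal I|+m)^{1/2}\,m\,\ell^{5/2}.$$

*Proof.* For a word $w$, let $[w]\subseteq[0,1)$ be the cell of numbers whose expansion starts with $w$. Let $w^-$ be $w$ without its last letter. For $1\le i\le\ell$ define the vector-valued function
$$\zeta_i=\big(\mathbf 1_{[w]}-B^{-1}\mathbf 1_{[w^-]}\big)_{|w|=i}.$$
Its values have Euclidean norm at most $1$.

*Choice of $\theta$.* Put $\Gamma=4\sqrt{M\ell}$. We choose $\theta$ so that
$$\Big\|\sum_{n=0}^{M-1}z^n\zeta_i(\theta_n)\Big\|\le\Gamma\qquad\text{whenever }z^M=1\text{ and }1\le i\le\ell.\tag{4}$$
Take the $M$ digits of a period independently and uniformly. The vector $\zeta_i(\theta_n)$ is a function of $i$ consecutive digits, and its average over the last of them is zero. So the terms with $n\le M-i$ are martingale differences.

Pinelis's inequality [11, Theorem 3.5] states that a sum of at most $M$ martingale differences of norm at most $1$ in a Hilbert space has norm at least $s$ with probability at most $2\exp(-s^2/2M)$. Take $s=3\sqrt{M\ell}$, and bound the fewer than $\ell$ remaining terms trivially. Then (4) fails with probability at most $2M\ell\exp(-9\ell/2)=o(1)$. We also exclude the period consisting only of the digit $B-1$.

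Taking $z=1$ in (4) and iterating over $i$, we see that each cell $[w]$ with $|w|=\ell$ contains at most $MB^{-\ell}+2\Gamma\ll\Gamma$ of the points $\theta_0,\dots,\theta_{M-1}$.

*Decomposition of $\varphi_j$.* Let $P_i$ denote averaging over the cells of length $B^{-i}$. An admissible function is nonconstant on at most $B$ cells of each length. Hence
$$P_i\varphi_j-P_{i-1}\varphi_j=c_{i,j}\cdot\zeta_i\qquad\text{with }\|c_{i,j}\|\le B.$$
Explicitly, the $w$-coordinate of $c_{i,j}$ is the mean of $\varphi_j$ on $[w]$ if $\varphi_j$ is nonconstant on $[w^-]$, and is $0$ otherwise.

We have $P_0\varphi_j=0$. The remainder $\varphi_j-P_\ell\varphi_j$ is bounded by $2$ and supported on at most $B$ cells of length $B^{-\ell}$. Each pair $(r,j)$ is used at most once, so the remainders contribute $O(m\Gamma)$ in total.

*The main terms.* Fix $i$, and put $T_J(r)=\sum_{j\in J}c_{i,j}\cdot\zeta_i(\theta_{r+j})$. For $z^M=1$,
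$$\sum_rT_J(r)z^r=\Big(\sum_{j\in J}c_{i,j}z^{-j}\Big)\cdot\Big(\sum_nz^n\zeta_i(\theta_n)\Big).$$
Parseval's identity on $\mathbb Z/M$ and (4) give
$$\sum_r|T_J(r)|^2\le\Gamma^2B^2|J|.$$

As in the Rademacher–Menshov argument, split each interval of $\mathcal I$ into dyadic intervals, at most two of each length. For a fixed length this gives at most $2|\mathcal I|$ distinct pairs $(r,J')$, and the sum of $|T_{J'}(r)|^2$ over them is at most $\Gamma^2B^2m$. By Cauchy–Schwarz they contribute at most $\Gamma B\sqrt{2|\mathcal I|m}$. Summing over $O(\ell)$ lengths and $\ell$ values of $i$ completes the proof. ∎

## 6. The main estimate

Fix $\theta$ from Lemma 7. Also fix an integer $t\in[0,B^m)$, a vector $u\in R^{\mathbb Z/M}$ and a real number $\gamma$. We treat $u$ as a free parameter because $u(t)$ depends on the array. A union bound will later allow us to take $u=u(t)$.

For $e\in R\setminus\{0\}$ put $f_k(e)=\mathbf 1[t_k\oplus e<t_k]$. Note that $\sum_{e\neq0}f_k(e)=t_k$.

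Given any array, an offset $r$ and a word $w$ of length $n\le m$, the *triangle of $(r,w)$* is the triangle with starting row $w^{[r]}-(u_r,\dots,u_{r+n-1})$ and multipliers $a_{k,r+i}$. Using its pair $(H,E)$, define
$$Z^*_r(w)=\sum_{h=1}^n\sum_{e\ne0}\big(\mathbf 1[(H,E)=(h,e)]-B^{-h}\big)f_{n-h}(e).\tag{5}$$
The subtracted terms sum to $(t\bmod B^n)/B^n$, so $|Z_r^*(w)|\le1$.

**Lemma 8.** *If the array is closed and $u=u(t)$, then $Z^*_r(w)=Z_r(t,w)$.*

*Proof.* Let $t'$ be the index given by Lemma 3 in the interval $[sB^n,(s+1)B^n)$ that contains $t$. Then
$$Z_r(t,w)=\mathbf 1[t'<t]-(t\bmod B^n)/B^n.$$
The starting row is the restriction of $u(t')-u(t)=\sum_{k<n}(t'_k\ominus t_k)A_k$. If $t'=t$, it is zero and the lemma holds.

Otherwise let $\kappa$ be the largest index with $t'_\kappa\ne t_\kappa$. Then $S_\kappa(u(t')-u(t))=(t'_\kappa\ominus t_\kappa)a_\kappa$. Hence $(H,E)=(n-\kappa,\,t'_\kappa\ominus t_\kappa)$, and $f_{n-H}(E)=\mathbf 1[t'<t]$. ∎

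Let $\xi_{r,0},\xi_{r,1},\dots$ be the base-$B$ digits of $\{\gamma-\theta_r\}$, so that
$$\xi_{r,j}=\big\lfloor B\{B^j\gamma-\theta_{r+j}\}\big\rfloor.\tag{6}$$
For digits $x,c$, let $\operatorname{sgn}(x,c)$ be $1$, $0$ or $-1$ according as $x>c$, $x=c$ or $x<c$. For $j<m$ put
$$w_{r,j,c}=\xi_{r,0}\cdots\xi_{r,j-1}c,\qquad Y_{r,j}=\sum_{c}\operatorname{sgn}(\xi_{r,j},c)\,Z^*_r(w_{r,j,c}).$$
Then $|Y_{r,j}|\le B$. By (ψ2), $Y_{r,j}$ depends only on the multipliers at positions $r,\dots,r+j$ modulo $M$.

**Proposition 9.** *For every $C>0$ there is $C'=C'(b,C)$ such that the following holds for all large $m$ and all $t,u,\gamma$. If $\mathcal R\subseteq[0,M)$ consists of $m$ consecutive offsets, then*
$$\mathbb P_0\Big(\Big|\sum_{r\in\mathcal R}\sum_{j<m}Y_{r,j}\Big|>C'm^{3/2}\ell^{5/2}\Big)\le\exp(-Cm).$$
*This event is local.*

*Proof.* The sum depends on an arc of at most $2m$ positions, so the event is local. In this proof, implied constants may also depend on $C$.

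Discard the terms with $r>M-L$ or $j<L-1$, at a cost of $O(m\ell)$. For the remaining terms write
$$k=j+1-L\in[0,m-L],$$
so that row $k$ of the triangle of $(r,w_{r,j,c})$ has length $L$. Let $\sigma_{r,k}\in R^L$ be this row for $c=\xi_{r,j}$. Let $\mathcal F_k$ be the σ-algebra generated by $a_0,\dots,a_{k-1}$. We use three facts.

**(a)** In forming $w_{r,j,c}^{[r]}$, the map $\psi$ is applied to $\max(0,r+j+1-M)\le k$ letters. By (ψ2), rows $0,\dots,k$ of the triangle are $\mathcal F_k$-measurable. Given $\mathcal F_k$, the rest is a random triangle as in Section 3, driven by the $a_{k',n}$ with $k\le k'<k+L$ and $r\le n<r+L$.

**(b)** By (ψ1), $\sigma_{r,k}$ consists of the first $L$ entries of row $k$ of a single triangle, namely that of $(r,\xi_{r,0}\cdots\xi_{r,m-1})$.

**(c)** For general $c$, row $k$ agrees with $\sigma_{r,k}$ except in the last entry. By (ψ3), the last entries agree exactly in the components belonging to $\Lambda(c,\xi_{r,j})$.

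**Step 1: fluctuations about the conditional means.** Split the variables $Y_{r,j}-\mathbb E[Y_{r,j}\mid\mathcal F_k]$ into $L^2$ classes according to the residues of $r$ and $k$ modulo $L$. Each class has at most $4m^2/L^2$ terms, each bounded by $2B$.

By (a), the terms of a class with the same $k$ are conditionally independent and centred given $\mathcal F_k$, and they are $\mathcal F_{k+L}$-measurable. So each class, ordered first by $k$ and then by $r$, is a martingale difference sequence. By the Azuma–Hoeffding inequality, its sum exceeds $C_1m^{3/2}/L$ in absolute value with probability at most $2\exp(-C_1^2m/(32B^2))$.

For large $C_1$ we conclude that, outside an event of probability $\frac12\exp(-Cm)$,
$$\Big|\sum_{r,j}\big(Y_{r,j}-\mathbb E[Y_{r,j}\mid\mathcal F_k]\big)\Big|\le C_1Lm^{3/2}.\tag{7}$$

**Step 2: the rows rarely change type.** For $k<m-L$, say that a *gap opens* at $(r,k,i)$ if the $i$th component of $\sigma_{r,k}$ is free and that of $\sigma_{r,k+1}$ is not.

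By (b) and (P), this requires $2\ell$ consecutive entries with nonzero parents to vanish. So it has probability at most $2^{-18\ell}\le m^{-18}$ given $\mathcal F_k$. The event is determined by $\mathcal F_k$ and the $a_{k,n}$ with $r\le n<r+L$.

Fix $i$ and the residue of $r$ modulo $L$, and let $G$ be the number of gaps that open. Events with the same $k$ are conditionally independent given $\mathcal F_k$. Hence
$$\mathbb E\,m^{G}\le(1+m^{-17})^{m^2}\le2,$$
and so $\mathbb P_0(G>C_2m/\ln m)\le2\exp(-C_2m)$. There are $\omega L\ll\ln m$ choices of $i$ and the residue. So, outside an event of probability $\frac12\exp(-Cm)$, only $O(m)$ gaps open in total. Assume this from now on.

Call $(r,k)$ *regular* if each component of $\sigma_{r,k}$ either is free or vanishes on $[\ell,L)$. The *type* $\tau$ of a regular pair records which components are free, and the value of $d$ for each of the others.

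Fix $r$ and a component, and let $\nu_r$ be the number of gaps that open at offset $r$. The values of $k$ at which the component is not free form at most $1+\nu_r$ maximal intervals. Let $[k_1,k_2]$ be one of them. Entry $\ell$ vanishes throughout this interval, so $d$ is constant on it by (P).

Also by (P), if row $k$ vanishes at $\ell$ and row $k+1$ vanishes on $[\ell,p)$, then row $k$ vanishes on $[\ell,p]$. Working down from $k_2$, we see that the component vanishes on $[\ell,L)$ whenever $k_1\le k\le k_2-\ell$.

Now take the common refinement over the $\omega$ components, and sum over $r$. Apart from $O(m\ell)$ exceptions, the pairs $(r,j)$ are partitioned into a family $\mathcal I$ of $O(m)$ sets $\{r\}\times J$. Here each $J$ is an interval on which $(r,k)$ is regular and has constant type. The exceptions contribute $O(m\ell)$ to the sum of the conditional means.

**Step 3: the conditional means.** Let $(r,k)$ be regular of type $\tau$. Let $c\ne\xi_{r,j}$, and put $\Lambda=\Lambda(c,\xi_{r,j})$, a proper subset of $\{1,\dots,\omega\}$.

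By (c), row $k$ of the triangle of $(r,w_{r,j,c})$ is nonzero, and $(\tau,\Lambda)$ determines each of its components up to similarity. Fix one such row for each $(\tau,\Lambda)$. Let $p_{\tau,\Lambda}(h,e)$ be the probability that the random triangle it generates has $(H,E)=(h,e)$.

By (a) and Lemma 5, applied in each component,
$$\mathbb P_0\big((H,E)=(h,e)\mid\mathcal F_k\big)=p_{\tau,\Lambda}(h,e)+O(\ell m^{-8})\qquad(h\le\ell).$$
By (2), the terms of (5) with $h>\ell$ have total conditional mean $O(m^{-9})$. Therefore
$$\mathbb E[Y_{r,j}\mid\mathcal F_k]=\sum_{h\le\ell}\sum_{e\ne0}\sum_\Lambda\big(p_{\tau,\Lambda}(h,e)-B^{-h}\big)\,f_{j+1-h}(e)\,g_\Lambda(\xi_{r,j})+O(m^{-7}),\tag{8}$$
where
$$g_\Lambda(x)=\sum_{c:\ \Lambda(c,x)=\Lambda}\operatorname{sgn}(x,c).$$
Since $\Lambda(c,x)$ is symmetric and $\operatorname{sgn}$ is antisymmetric, $\sum_xg_\Lambda(x)=0$.

Fix $h,e,\Lambda$. Put $\varphi_j=0$ for $j<L-1$, and otherwise
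$$\varphi_j(y)=B^{-1}f_{j+1-h}(e)\,g_\Lambda\big(\lfloor B\{B^j\gamma-y\}\rfloor\big).$$
These functions are admissible and do not depend on $r$. By (6),
$$f_{j+1-h}(e)\,g_\Lambda(\xi_{r,j})=B\varphi_j(\theta_{r+j}).$$

The coefficient $p_{\tau,\Lambda}(h,e)-B^{-h}$ is constant on each member of $\mathcal I$. By (2), it is at most $2^{-9(h-1)}$ in absolute value. Lemma 7 holds for every family, so it applies to the random family $\mathcal I$. Hence the terms of (8) with the given $h,e,\Lambda$ sum to $O(2^{-9h}m^{3/2}\ell^{5/2})$.

Summing over $h,e,\Lambda$ gives
$$\Big|\sum_{r,j}\mathbb E[Y_{r,j}\mid\mathcal F_k]\Big|\ll m^{3/2}\ell^{5/2}.$$
Together with (7), this proves the proposition. ∎

## 7. Proof of Theorem 1

**A finite orbit.** Put $N_m=MB^m$. We show that for every large $m$ there is a rational $y_m\in[0,1)$ with
$$\Delta_N(y_m;B)\ll m^{3/2}\ell^{5/2}\qquad(1\le N\le N_m).\tag{9}$$

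Split $[0,M)$ into ten sets $\mathcal R$ of $m$ consecutive offsets. Consider the events of Proposition 9 for these sets, for all $t$ and $u$, and for all $\gamma\in B^{-m}\mathbb Z\cap[0,1)$. There are $10B^{12m}$ such events. If $C$ is large in terms of $b$, Lemma 6 gives a closed array that avoids them all.

Let $\alpha$ be the number with base-$B$ expansion $0.\mathbf X$, and put $y_m=\{\alpha+\theta\}$. For $t<B^m$ and $\eta\in[0,1)$, define
$$F_r(t,\eta)=\#\{0\le t'<t:\{B^{t'M+r}\alpha\}<\eta\}-t\eta.$$

Take $u=u(t)$ and $\eta=\{\gamma-\theta_r\}$, with $\gamma$ in the grid above. The interval $[0,\eta)$ is the disjoint union of the cells $[w_{r,j,c}]$ with $j<m$ and $c<\xi_{r,j}$, together with part of one cell of length $B^{-m}$. By Lemma 3, that last cell contains at most one of the points. Hence
$$F_r(t,\eta)=\sum_{j<m}\ \sum_{c<\xi_{r,j}}Z_r(t,w_{r,j,c})+O(1).$$

Put $z_j=Z_r(t,\xi_{r,0}\cdots\xi_{r,j-1})$, with $z_0=0$. The sum of $Z_r(t,w_{r,j,c})$ over all $c$ is $z_j$, and the term with $c=\xi_{r,j}$ is $z_{j+1}$. So Lemma 8 gives
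$$\sum_{c<\xi_{r,j}}Z_r(t,w_{r,j,c})=\tfrac12(z_j-z_{j+1})+\tfrac12Y_{r,j}.$$
The first part telescopes. By the choice of the array,
$$\sum_{r<M}F_r(t,\{\gamma-\theta_r\})=\tfrac12\sum_{r<M}\sum_{j<m}Y_{r,j}+O(m)=O(m^{3/2}\ell^{5/2}).\tag{10}$$

For $\eta\in[0,1)$ we have the identity $\mathbf 1[\{y\}<\eta]-\eta=\{y-\eta\}-\{y\}$. Since $\theta_{t'M+r}=\theta_r$, it gives
$$\#\{n<tM:\{B^ny_m\}<\gamma\}-tM\gamma=\sum_{r<M}\Big(F_r(t,\{\gamma-\theta_r\})-F_r(t,\{-\theta_r\})\Big).$$
By (10), applied at $\gamma$ and at $0$, this is $O(m^{3/2}\ell^{5/2})$.

Passing from grid points to arbitrary $\gamma$ costs at most $tMB^{-m}\le M$, by monotonicity. Passing from $tM$ to arbitrary $N\le N_m$ also costs at most $M$. This proves (9).

For each $m$ there are finitely many closed arrays and finitely many $M$-periodic $\theta$. We can therefore compute a suitable $y_m$ by minimizing $\max_{N\le N_m}\Delta_N(y_m;B)$ over them.

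**Concatenation.** Let $m$ run through the powers of $2$ from a large $m_0$ onwards. Let the base-$B$ expansion of $x$ consist of successive *stages*, where stage $m$ is the first $N_m$ digits of $y_m$. By (9), this expansion is not eventually equal to $B-1$. The number $x$ is computable.

Apart from the last $2m$ points, each point of the orbit of $x$ in stage $m$ is within $B^{-2m}$ of the corresponding point of the orbit of $y_m$. So on any initial part of stage $m$, the counting error for any interval is
$$O\big(m^{3/2}\ell^{5/2}+m+N_mB^{-2m}\big)=O\big(m^{3/2}(\log m)^{5/2}\big).$$
These bounds grow geometrically from stage to stage, so their sum is dominated by the last one. If the $N$th point lies in stage $m>m_0$, then $N\ge N_{m/2}\ge B^{m/2}$. Hence
$$\Delta_N(x;B)\ll(\log N)^{3/2}(\log\log N)^{5/2}.$$

**Return to base $b$.** Write $n=10n'+s$ with $0\le s<10$. Then $\{b^nx\}=\{b^s\{B^{n'}x\}\}$. The preimage of an interval under $y\mapsto\{b^sy\}$ is a union of $b^s$ intervals with the same total length. Therefore
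$$\Delta_N(x;b)\le10B\max_{N'\le N}\Delta_{N'}(x;B),$$
and Theorem 1 follows. ∎
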